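\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[bookmarks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newenvironment{proof}{\par\noindent\textbf{Proof.}\ }{\hfill$\square$\par\medskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{hypothesis}[theo]{Hypothesis}
\newtheorem{remark}[theo]{Remark}

\begin{document}
\title{Almost sure Weyl law for the decay rates of damped waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
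\maketitle

\begin{abstract}
We determine the asymptotic distribution of the decay rates of a damped wave
equation, scalar or vector valued, on an arbitrary closed Riemannian manifold.
Suppose that the coefficients are symmetric matrices, and that the damping or
the potential contains a random Fourier series. We show (a) that \textit{almost
surely} the decay rates are distributed like the Lyapunov exponents of the
damping along the geodesic flow, which in the scalar case are its Birkhoff
averages, and (b) that the eigenmodes split according to the Oseledets
filtration. Nothing is assumed about the flow. For the scalar equation the law
holds for a prevalent set of smooth dampings.
\end{abstract}
\selectlanguage{french}
\begin{abstract}
Sur une vari\'et\'e riemannienne ferm\'ee quelconque, les taux de
d\'ecroissance d'un syst\`eme sym\'etrique d'ondes amorties \`a coefficients
al\'eatoires se r\'epartissent \textit{presque s\^urement} comme les exposants
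de Lyapounov de l'amortissement le long du flot g\'eod\'esique.
\end{abstract}
\selectlanguage{english}
\tableofcontents

\section{Introduction}
The spectrum of a non-self-adjoint differential operator is unstable, and
M.~Hager \cite{Ha} discovered that the instability produces order: after a small
random perturbation, the eigenvalues follow the Weyl law attached to the complex
valued principal symbol. W.~Bordeaux Montrieux \cite{BM} showed, for elliptic
systems on the circle, that a single perturbation works at all high frequencies,
so that the law holds almost surely. With J.~Sj\"ostrand \cite{BMSj}, and on the
basis of \cite{HaSj,Sj2}, he then treated scalar operators on compact manifolds.
A recent survey is \cite{Vo}.

These theorems locate the eigenvalues on the scale of the principal symbol. When
that symbol is real, they do not describe the imaginary parts. The basic example
is the damped wave equation
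\begin{equation}\label{dw}
(\partial_t^2+2a(x)\partial_t+\Delta+V(x))u=0
\end{equation}
on a closed Riemannian manifold, where $\Delta\ge0$ is the Laplacian. Its
eigenfrequencies are the numbers $\tau$ for which there is a solution
$e^{i\tau t}v(x)\neq0$. Their real parts obey the usual Weyl law \cite{MM,Sj1}.
The problem is to find the distribution of the \textit{decay rates} $\im\tau$.

Geometric optics suggests that, for a real scalar damping, they should be
distributed like the averages of $a$ along geodesics. G.~Lebeau \cite{Le} proved
that asymptotically they lie between the extreme averages. Sj\"ostrand
\cite{Sj1} proved that, apart from a set of density zero, they lie
asymptotically between the essential infimum and supremum of the Birkhoff
average. This answers the question when the flow is ergodic, and
N.~Anantharaman \cite{An} bounded the deviations in negative curvature. The
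distribution was studied numerically for planar domains by M.~Asch and Lebeau
\cite{AL}. As far as we know, a limit other than a point mass has been
established only for special flows: on Zoll manifolds by M.~Hitrik \cite{Hi},
and for analytic completely integrable systems in dimension two by Hitrik and
Sj\"ostrand \cite{HiSj}. For systems, G.~Klein \cite{Kl} showed that most decay
rates lie between the extreme Lyapunov exponents of the damping. This leaves
their distribution open even for ergodic flows.

Here we solve the problem in the almost sure sense of \cite{BM}, for every
metric and for symmetric systems of any size. We prove that almost surely
\begin{equation}\label{main}
\#\{\tau:\ 0\le\re\tau\le\lambda,\ \im\tau\in J\}
=\frac1{(2\pi)^n}\iint_{|\xi|\le\lambda}m_J(x,\xi)\,dx\,d\xi+o(\lambda^n),
\end{equation}
where $m_J(x,\xi)$ is the number of Lyapunov exponents in the interval $J$ along
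the geodesic issued from $(x,\xi)$. This has the same form as the law of
\cite{BM}, with Lyapunov exponents in place of the eigenvalues of the principal
symbol.

The difficulty is that two logarithms compete. At frequency $\lambda$, a random
perturbation bounds the small singular values from below by a power of
$\lambda$, so each of them may cost $\log\lambda$ in the logarithm of a
determinant. Hence their proportion must be $o(1/\log\lambda)$. But the
classical dynamics describes the waves only for times of order $\log\lambda$,
and the ergodic theorem comes with no rate. We show that time $T$ of the
dynamics bounds this proportion by $o(1/T)$, which is exactly enough.

Several ideas come from earlier work. The general scheme (regularize a
determinant, count the small singular values, bound the least one) is that of
\cite{HaSj}, and of Girko's method for random matrices. The use of symmetry for
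multiplicative perturbations is due to Sj\"ostrand \cite{Sj2}. Eigenvalues were
compared with singular values of a long time propagator by Nonnenmacher and
Schenck \cite{NS} for damped quantum maps, and by Haagerup and Schultz
\cite{HaSc} in finite von Neumann algebras. The factorization in
Section~\ref{s3} is a standard device of control theory \cite{LR}.

\section{Statement of the results}
Let $M$ be a smooth, compact, connected Riemannian manifold of dimension
$n\ge2$, without boundary. Put $H=\sqrt\Delta$, and let $(e_j)$ be a real
orthonormal basis with $He_j=\mu_je_j$. We write
$\langle\mu\rangle=(1+\mu^2)^{1/2}$. In (\ref{dw}), $u$ takes values in $\C^r$,
and
\[
a\in C^\beta(M;\C^{r\times r})\ \text{ for some }\beta\in(0,1),\qquad
V\in L^\infty(M;\C^{r\times r}).
\]
No sign condition is imposed. We write (\ref{dw}) as
$\partial_t(u,\dot u)=i\mathcal A(u,\dot u)$ in the energy space
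$H^1\times L^2$, with squared norm $\|\langle H\rangle u\|^2+\|\dot u\|^2$. The
eigenfrequencies are the eigenvalues of $\mathcal A$, counted with algebraic
multiplicity. They coincide, with multiplicities, with the characteristic values
of the Fredholm family
\[
P(\tau)=\Delta-\tau^2+2i\tau a+V:\ H^2\to L^2 .
\]
Only finitely many of them have their real part in a given bounded interval.

Let $\varphi_t$ be the geodesic flow on the unit tangent bundle $SM$, and $d\rho$
the Liouville probability measure. Regarding $a$ as a function on $SM$, define
\[
\partial_tG_t(\rho)=-a(\varphi_t\rho)\,G_t(\rho),\qquad G_0=1 .
\]
By Oseledets' theorem \cite{Ru}, for almost every $\rho$ the limit
\begin{equation}\label{osel}
\Gamma(\rho)=-\lim_{t\to+\infty}\frac1{2t}\log(G_t^*G_t)
\quad\text{exists, and}\quad
\|(G_te^{t\Gamma})^{\pm1}\|=e^{o(t)} .
\end{equation}
The eigenvalues $\gamma_1(\rho),\dots,\gamma_r(\rho)$ of $\Gamma(\rho)$ are the
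Lyapunov exponents, with the sign chosen so that they are decay rates. Let
$\nu_a$ be their distribution:
\[
\int f\,d\nu_a=\frac1r\sum_{k=1}^r\int_{SM}f(\gamma_k(\rho))\,d\rho .
\]
If $r=1$, then $\gamma_1$ is the Birkhoff average of $\re a$.

For $0<\theta\le1$ and large $\lambda$ we use the frequency window
\begin{equation}\label{window}
w=\lambda^\theta,\qquad I=[\lambda,\lambda+w),\qquad
\Pi=1_I(H)\ \text{ on }L^2(M;\C^r),\qquad d=\mathrm{rank}\,\Pi .
\end{equation}

\begin{definition}\label{def}
The pair $(a,V)$ \emph{obeys the Weyl law} if, for every $\theta\in(0,1]$ and
every continuous function $f$,
\[
\frac1d\sum_{\re\tau\in I}f(\im\tau)\longrightarrow\int f\,d\nu_a,
\qquad\lambda\to\infty .
\]
\end{definition}
Summing over windows, this gives (\ref{main}) for every interval $J$ whose end
points are not atoms of $\nu_a$.

\paragraph{Asymptotics for given coefficients.}
One inequality always holds, and a weak resolvent bound turns it into an
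equality.

\begin{theo}\label{T1}
(a) For every pair $(a,V)$, every $\theta\in(0,1]$ and every convex function
$f:\R\to\R$,
\[
\limsup_{\lambda\to\infty}\frac1d\sum_{\re\tau\in I}f(\im\tau)\le\int f\,d\nu_a .
\]
(b) Suppose that, for some $m$, the bound $\|P(\tau)^{-1}\|\le(\re\tau)^m$ holds
for large $\re\tau$ outside a set of finite area. Then $(a,V)$ obeys the Weyl
law.
\end{theo}

\begin{remark}\label{counter}\textnormal{
The law can fail, as a rotation argument in the manner of \cite{Ch} shows. On the
round sphere $S^2$ take $r=1$, $V=0$ and $a_z=1+z(x_1+ix_2)^2$. The regularized
determinant $\det_2(P(\tau)(\Delta+1)^{-1})$ is entire in $z$. By rotation
invariance it depends only on $|z|$, so it is independent of $z$. Hence all but
finitely many decay rates of $a_1$ equal $1$. On the other hand, the average of
$\re a_1$ on the great circle with unit normal $(n_1,n_2,n_3)$ is
$1-(n_1^2-n_2^2)/2$. We do not know whether the law can fail for a real
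symmetric damping.}
\end{remark}

\paragraph{Almost sure asymptotics.}
Consider the random Fourier series
\begin{equation}\label{series}
q_\omega(x)=\sum_j\sigma_j\,\xi_j(\omega)\,e_j(x),\qquad 0<\sigma_j\le1 .
\end{equation}

\begin{hypothesis}\label{H}
The $\xi_j$ are real symmetric $r\times r$ matrices. The entries $\xi_j^{kl}$,
for all $j$ and $k\le l$, are independent. The diagonal entries have densities
bounded by a common constant. For some $\beta>0$, the series (\ref{series})
converges almost surely in $C^\beta$.
\end{hypothesis}
For instance, the entries may be standard Gaussians, or uniform on $[-1,1]$, with
$\sigma_j=\delta\langle\mu_j\rangle^{-s}$, $s>2n$ and $0<\delta\le1$. The
off-diagonal entries may also vanish. The perturbation can thus be as small as
we wish in any given $C^k$ norm. The following is our main theorem.

\begin{theo}\label{T2}
Let $a_0$ be H\"older continuous and $V_0$ bounded, both with values in the
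complex symmetric matrices. Assume Hypothesis \ref{H}, and
$\sigma_j\ge c\langle\mu_j\rangle^{-s}$ for some $c,s>0$. Then almost surely both
$(a_0+q_\omega,V_0)$ and $(a_0,V_0+q_\omega)$ obey the Weyl law.
\end{theo}

In particular, if the flow is ergodic, the eigenfrequencies gather on the $r$
lines $\im\tau=\gamma_k$, with a share $1/r$ for each $k$. In the example of
Remark \ref{counter}, an arbitrarily small real random potential spreads the
decay rates over $[1/2,3/2]$. A system with Hermitian coefficients is covered
after it is rewritten as a real symmetric system of size $2r$; the perturbation
is then only $\R$-linear in the original unknown.

The lower bound on $\sigma_j$ limits the smoothness of $q_\omega$. It can be
relaxed enough to reach $C^\infty$.

\begin{theo}\label{T3}
(a) There is a compactly supported probability measure on $C^\infty(M;\R)$,
depending only on the metric, with the following property. For $r=1$, every
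$a_0\in C^\infty(M)$ and every $V_0\in L^\infty(M)$, the pair $(a_0+q,V_0)$ obeys
the Weyl law for almost every $q$.\\
(b) Let $r\ge1$, and let $a_0$ be symmetric and H\"older continuous. There is a
compactly supported probability measure on the smooth real diagonal matrix
fields such that, for every bounded symmetric $V_0$, the pair $(a_0,V_0+q)$ obeys
the Weyl law for almost every $q$.
\end{theo}
Part (a) says that on every closed manifold the law holds for a set of smooth
dampings which is prevalent in the sense of \cite{HSY}.

\paragraph{Asymptotics of the eigenmodes.}
A wave $e^{i(\tau t+x\cdot\xi)}$ with $\tau>0$ travels in the direction $-\xi$.
Accordingly, we fix a continuous linear map $b\mapsto\Op(b)$ from
$C^\infty(SM;\C^{r\times r})$ to classical pseudodifferential operators of order
$0$, such that $\Op(b)$ has principal symbol $b(x,-\xi/|\xi|)$.

\begin{theo}\label{T4}
Suppose that $(a,V)$ obeys the Weyl law, that $0<\theta\le1/3$, and that $y$ is
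not an atom of $\nu_a$. Let $\mathcal S$ be the sum of the generalized
eigenspaces of $\mathcal A$ with $\re\tau\in I$ and $\im\tau>y$, and let
$(u_j,\dot u_j)$ be an orthonormal basis of $\mathcal S$. Then for every smooth
$b$,
\[
\frac2d\sum_j\langle\Op(b)\dot u_j,\dot u_j\rangle\longrightarrow
\frac1r\int_{SM}\tr\big(b\,1_{(y,\infty)}(\Gamma)\big)\,d\rho .
\]
\end{theo}
For $r=1$, the modes with decay rate above $y$ thus span a space which fills the
invariant set where the Birkhoff average exceeds $y$, however irregular that set
is.

\medskip
The proof is arranged as follows. Section \ref{s3} contains two inequalities for
an arbitrary matrix $L$. They estimate a regularized determinant, and the number
of quasimodes, in terms of $e^{tL}$ on a finite time interval. In Section
\ref{s4} we evaluate these quantities for the damped propagator. A Grushin
problem (Section \ref{s5}) transfers the result to $P(\tau)$, and Theorem
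\ref{T1} follows (Section \ref{s6}). Randomness enters only in Section \ref{s7},
where we verify the resolvent bound. Sections \ref{s8} and \ref{s9} contain the
proofs of the other theorems.

\paragraph{Reminders and notation.}
We write $\tau=\mu+iy$ and $N=\lambda^{n-1}$. The singular values of a matrix $X$
are denoted by $s_j(X)$, and $\re X=(X+X^*)/2$.

We use the following facts from \cite[\S18.1, \S29.1]{Ho}. In them
$|b|=\|b\|_{C^{j_0}}$, for a fixed and sufficiently large $j_0$. That finitely
many derivatives suffice follows from the uniform boundedness principle.

(i) $\|\Op(b)\|+\|[H,\Op(b)]\|\le C|b|$. The operators
\[
\Op(b)^*-\Op(b^*),\qquad
i[H,\Op(b)]+\Op\big(\partial_t(b\circ\varphi_t)|_{t=0}\big),
\]
and $\Op(b)-b$ if $b$ depends only on $x$, are $\cO(|b|)$ from $H^{-1}$ to $L^2$.
Likewise $\Op(b)\Op(b')-\Op(bb')$ is $\cO(|b||b'|)$ from $H^{-1}$ to $L^2$.

(ii) The sharp G\aa rding inequality gives
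$\|\Op(b)u\|\le\|b\|_\infty\|u\|+C|b|\,\|u\|_{H^{-1/2}}$.

(iii) The local Weyl law reads, with $c_M=(2\pi)^{-n}\mathrm{vol}\{|\xi|\le1\}$,
\[
\tr\big(1_{[0,\lambda)}(H)\Op(b)\big)=c_M\lambda^n\int_{SM}\tr b\,d\rho+\cO(N|b|).
\]
In particular $d\asymp Nw$, and a unit interval near $\lambda$ contains $\cO(N)$
of the $\mu_j$.

Let $K_0\ge\|a\|_\infty+2$ and $K=2K_0+1$. For a unit vector $v$ we have
$|\im\langle P(\tau)v,v\rangle|\ge2\mu|y|-2|\tau|\|a\|_\infty-\|V\|_\infty$.
Therefore
\begin{equation}\label{strip}
\|P(\tau)^{-1}\|\le1\qquad\text{if }|y|\ge K_0\text{ and }\mu\text{ is large.}
\end{equation}
A long window is a union of shorter ones, up to a negligible remainder. From now
on we therefore assume that $\theta\le1/3$.

\section{Preliminary results and quasimodes}\label{s3}
In this section $L$ is any $d\times d$ matrix with $\|\re L\|\le K$, so that
$\|e^{tL}\|\le e^{K|t|}$. No bound on $L_0=(L-L^*)/2$ is needed. For
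$0<\alpha\le1$ and $\mu\in\R$ put
\begin{gather*}
\psi_\alpha(\mu)=\frac12\sum_j\log\big(s_j(L-i\mu)^2+\alpha^2\big),\qquad
\psi^0(\mu)=\log|\det(L_0-i\mu)|,\\
\Psi_\alpha=\frac1\pi\int_\R(\psi_\alpha-\psi^0)\,d\mu .
\end{gather*}
For an invertible matrix $X$ let
\[
\ell(X)=\sum_j|\log s_j(X)|=\log\|{\wedge}X\|+\log\|{\wedge}X^{-1}\|,
\]
where ${\wedge}X$ is the action on the full exterior algebra. The second
expression shows that $\ell(XY)\le\ell(X)+\ell(Y)$.

\begin{prop}\label{P1}
(a) If $i\mu$ is at distance at least $8K$ from the spectrum of $L_0$, then
$|\psi_\alpha(\mu)-\psi^0(\mu)|\le16K^2\|(L_0-i\mu)^{-1}\|_\HS^2$. In particular
the integral $\Psi_\alpha$ converges.\\
(b) For every $T>0$,
\begin{equation}\label{twosided}
\ell(e^{TL})-d\log\frac{3K}\alpha\ \le\ T\,\Psi_\alpha\ \le\
\ell(e^{TL})+d\,\alpha e^{2KT}.
\end{equation}
\end{prop}

\begin{proof}
We first solve the Riccati equation
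\begin{equation}\label{ric}
XL+L^*X=\alpha(1-X^2),\qquad X>0 .
\end{equation}
Let $X$ be a solution. Testing (\ref{ric}) on an eigenvector of $X$ with
eigenvalue $\xi$ gives $|\xi-\xi^{-1}|\le2K/\alpha$, so
\begin{equation}\label{apriori}
\|X^{\pm1}\|\le3K/\alpha .
\end{equation}
The matrix $L_1=L+\alpha X$ satisfies
\begin{equation}\label{lyap}
XL_1+L_1^*X=\alpha(1+X^2)>0 .
\end{equation}
Hence its eigenvalues have positive real part, and the linearization
$Y\mapsto YL_1+L_1^*Y$ of (\ref{ric}) is invertible. The set of $s\in[0,1]$ for
which (\ref{ric}) is solvable with $sL$ in place of $L$ is therefore open and
closed. It contains $0$, with $X=1$, so a solution exists.

By (\ref{ric}), $(L_1-i\mu)^*(L_1-i\mu)=(L-i\mu)^*(L-i\mu)+\alpha^2$. Thus
\begin{equation}\label{factor}
\psi_\alpha(\mu)=\log|\det(L_1-i\mu)| .
\end{equation}

(a) The matrix $L_1-L_0$ is Hermitian, of norm at most $4K$. So
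$R=(L_1-L_0)(L_0-i\mu)^{-1}$ has norm at most $1/2$ and purely imaginary trace.
It follows that $\big|\log|\det(1+R)|\big|\le\|R\|_\HS^2$.

(b) For $\zeta\in\C$, as $t\to\infty$,
\[
\int_{-t}^t\log|\zeta-i\mu|\,d\mu=2t\log t-2t+\pi|\re\zeta|+o(1).
\]
Together with (\ref{factor}) and (\ref{lyap}), this gives
\[
\Psi_\alpha=\re\tr L_1=\frac\alpha2\,\tr(X+X^{-1}).
\]
Let $\widetilde L=X^{1/2}LX^{-1/2}$. By (\ref{ric}),
$\re\widetilde L=\frac\alpha2(X^{-1}-X)$, and the trace norm of this matrix is at
most $\Psi_\alpha$. Hence $\ell(e^{t\widetilde L})\le t\Psi_\alpha+o(t)$ as
$t\to0^+$, and subadditivity gives $\ell(e^{T\widetilde L})\le T\Psi_\alpha$.
Since $\ell(e^{TL})\le\ell(e^{T\widetilde L})+\ell(X)$, the lower bound in
(\ref{twosided}) follows from (\ref{apriori}).

For the upper bound put
\[
\mathbb L=\begin{pmatrix}L&\alpha\\ \alpha&-L^*\end{pmatrix},\qquad
\mathbb L_0=\begin{pmatrix}L&0\\0&-L^*\end{pmatrix}.
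\]
By (\ref{ric}), $\mathbb L(v,Xv)=(L_1v,XL_1v)$. So
$e^{T\Psi_\alpha}=|\det e^{TL_1}|$ is at most the product of the $d$ largest
singular values of $e^{T\mathbb L}$. For $e^{T\mathbb L_0}$ this product equals
$\exp\ell(e^{TL})$. Finally, Gronwall's lemma gives
$\|e^{-T\mathbb L_0}e^{T\mathbb L}\|\le\exp(\alpha e^{2KT})$.
\end{proof}

The next estimate counts quasimodes. Its point is the factor $1/T$. Put
\begin{equation}\label{Z}
Z=\int_0^Te^{tL^*}e^{tL}\,dt,\qquad Z'=\int_{T/4}^{3T/4}e^{tL^*}e^{tL}\,dt .
\end{equation}

\begin{prop}\label{P2}
Let $k(\mu)$ be the number of singular values of $L-i\mu$ which are at most
$e^{-4KT}$. If $T$ is large enough, depending only on $K$, then
\[
\int_\R k(\mu)\,d\mu\le\frac{16\pi}T\,\tr(Z^{-1}Z').
\]
\end{prop}

\begin{proof}
For $0\le s\le T$ define
\[
R_s(\mu)=e^{sL}Z^{-1}\int_0^Te^{i(t-s)\mu}e^{tL^*}\,dt .
\]
Let $u$ be a unit vector with $\|(L-i\mu)u\|\le e^{-4KT}$. Then
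$\|e^{tL}u-e^{it\mu}u\|\le Te^{-3KT}$ for $0\le t\le T$, and therefore
\[
\Big\|\int_0^Te^{it\mu}e^{tL^*}u\,dt-Zu\Big\|\le T^2e^{-2KT}.
\]
Since $\|Z^{-1}\|\le e^{2K}$ for $T\ge1$, we get, for large $T$,
\[
\|R_s(\mu)u-u\|\le T^2e^{2K-KT}+Te^{-3KT}\le\tfrac12 .
\]
Applying this to $k(\mu)$ orthonormal singular vectors gives
$k(\mu)\le4\|R_s(\mu)\|_\HS^2$. By Plancherel's formula,
\[
\int_\R\|R_s(\mu)\|_\HS^2\,d\mu
=2\pi\int_0^T\|e^{sL}Z^{-1}e^{tL^*}\|_\HS^2\,dt
=2\pi\,\tr\big(Z^{-1}e^{sL^*}e^{sL}\big).
\]
It remains to average over $s\in[T/4,3T/4]$.
\end{proof}

\section{Semiclassical reduction}\label{s4}
We shall apply Section \ref{s3} on $\mathrm{Ran}\,\Pi$, with
\begin{equation}\label{B}
A=\Pi a\Pi,\qquad B=H+iA,\qquad L=L_y=iB+y,\qquad |y|\le K_0+1 .
\end{equation}
Then $\|\re L_y\|\le K$ and $L_y-i\mu=i(B-\tau)$. The anti-Hermitian part
$i\,\re B$ of $L_y$ does not depend on $y$. For matrices on
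$\mathrm{Ran}\,\Pi$ we write $\|X\|_2=d^{-1/2}\|X\|_\HS$.

\begin{lemma}\label{calc}
There are $c,C>0$ and linear maps $b\mapsto\cT_b$, from $C^0(SM;\C^{r\times r})$
to matrices on $\mathrm{Ran}\,\Pi$, such that $\|\cT_b\|\le C\|b\|_\infty$ and
the following holds. If $\|b\|_{C^\beta},\|b'\|_{C^\beta}\le1$, then each of
\begin{gather*}
\|\cT_b^*-\cT_{b^*}\|_2,\qquad\|\cT_b\cT_{b'}-\cT_{bb'}\|_2,\qquad
\Big|\frac1d\tr\cT_b-\frac1r\int\tr b\,d\rho\Big|,\\
e^{-C|t|}\,\|e^{-itH}\cT_be^{itH}-\cT_{b\circ\varphi_t}\|_2\quad(t\in\R)
\end{gather*}
is at most $C\lambda^{-c}$. So is $\|\cT_b-\Pi b\Pi\|_2$ if $b$ depends only on
$x$.
\end{lemma}

\begin{proof}
For smooth $b$ let $S_b=\Pi\Op(b)\Pi$. We claim that the five quantities, with
$S$ in place of $\cT$, are $\cO(w^{-1/2}|b|)$, or $\cO(w^{-1/2}|b||b'|)$ for the
product. For the adjoint and for functions of $x$ this follows from (i), and for
the trace from (iii). For the flow, (i) shows that the derivative in $s$ of
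$e^{-isH}S_{b\circ\varphi_{t-s}}e^{isH}$ is
$\cO(\lambda^{-1}|b\circ\varphi_{t-s}|)$, and
$|b\circ\varphi_t|\le Ce^{C|t|}|b|$.

For the product, let $u$ be a unit eigenvector of $H$ with eigenvalue $\mu\in I$.
Then $(H-\mu)\Op(b')u=[H,\Op(b')]u$, so
\[
\|(1-\Pi)\Op(b')u\|\le C|b'|\,\langle\mathrm{dist}(\mu,\partial I)\rangle^{-1}.
\]
Summing the squares gives
$\|(1-\Pi)\Op(b')\Pi\|_\HS^2\le CN|b'|^2\le Cd\,|b'|^2/w$. With (i), this proves
the claim.

Now let $b\mapsto b_\varepsilon$ be a linear mollification, so that
\[
\|b-b_\varepsilon\|_\infty\le C\varepsilon^\beta\|b\|_{C^\beta},\qquad
\|b_\varepsilon\|_{C^j}\le C_j\varepsilon^{-j}\|b\|_\infty .
\]
Take $\varepsilon=w^{-1/(8j_0)}$ and $\cT_b=S_{b_\varepsilon}$. By (ii),
$\|S_g\|\le\|g\|_\infty+C\lambda^{-1/2}|g|$ for smooth $g$. We apply this to
$g=b_\varepsilon$, to $g=b_\varepsilon b'_\varepsilon-(bb')_\varepsilon$ and to
$g=b_\varepsilon\circ\varphi_t-(b\circ\varphi_t)_\varepsilon$. When $b$ depends
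only on $x$, we also apply it to the difference between $b_\varepsilon$ and a
mollification of $b$ on $M$. Together with the claim, this gives the lemma.
\end{proof}

The classical counterparts of (\ref{Z}) are
\begin{gather*}
z=\int_0^Te^{2yt}G_t^*G_t\,dt,\qquad z'=\int_{T/4}^{3T/4}e^{2yt}G_t^*G_t\,dt,\\
\epsilon_a(T,y)=\frac1r\int_{SM}\tr(z^{-1}z')\,d\rho\ \in[0,1].
\end{gather*}

\begin{prop}\label{P3}
There is $c_0>0$ such that, uniformly for $1\le T\le c_0\log\lambda$ and
$|y|\le K_0+1$,
\begin{align}
\frac1d\,\ell(e^{TL_y})&=\frac1r\int_{SM}\ell(e^{yT}G_T)\,d\rho+\cO(1),\label{q1}\\
\frac1d\,\tr(Z^{-1}Z')&=\epsilon_a(T,y)+\cO(\lambda^{-c_0}).\label{q2}
\end{align}
\end{prop}

\begin{proof}
Write $X\approx b$ if
\[
\|X\|+\|b\|_{C^\beta}\le e^{CT}\qquad\text{and}\qquad
\|X-\cT_b\|_2\le e^{CT}\lambda^{-c},
\]
with $C$ independent of $\lambda$, $T$ and $y$. By Lemma \ref{calc}, this
relation is preserved by sums, products, adjoints and integrals over
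subintervals of $[0,T]$, and it implies
\[
d^{-1}\tr X=r^{-1}\int\tr b\,d\rho+\cO(e^{C'T}\lambda^{-c}).
\]
It is also preserved by inversion when $\|X^{-1}\|$ and $\|b^{-1}\|_\infty$ are
at most $e^{CT}$, because $X^{-1}-\cT_{b^{-1}}=X^{-1}(1-X\cT_{b^{-1}})$.

We have $e^{tL_y}=e^{yt}e^{itH}W(t)$, where $W(0)=1$ and
$W'=-e^{-itH}Ae^{itH}W$. Gronwall's lemma gives $\|G_t\|_{C^\beta}\le e^{CT}$ on
$[0,T]$. By Lemma \ref{calc}, $\cT_{G_t}$ solves the same Cauchy problem as $W$,
up to errors $\cO(e^{CT}\lambda^{-c})$ in $\|\cdot\|_2$. Hence $W(t)\approx G_t$,
and
\begin{equation}\label{egorov}
e^{tL_y^*}e^{tL_y}\approx e^{2yt}G_t^*G_t,\qquad0\le t\le T .
\end{equation}
It follows that $Z^{-1}Z'\approx z^{-1}z'$. This proves (\ref{q2}) if $c_0$ is
small enough.

For (\ref{q1}), note that if $U$ is an invertible $d\times d$ matrix and
$X=U^*U$, then
\[
2\ell(U)+\cO(d)=\sum_\pm\log\det(1+X^{\pm1})
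=\sum_\pm\int_0^1\tr\big(X^{\pm1}(1+sX^{\pm1})^{-1}\big)\,ds .
\]
We apply this identity, in dimensions $d$ and $r$, to the two sides of
(\ref{egorov}) at $t=T$.
\end{proof}

\begin{lemma}\label{class}
(a) As $T\to\infty$,
\[
\frac1{rT}\int_{SM}\ell(e^{yT}G_T)\,d\rho\longrightarrow
\Phi(y):=\int|y-\gamma|\,d\nu_a(\gamma).
\]
(b) There is a non-increasing function $\epsilon(T)\ge1/T$, tending to $0$, such
that for all large $T$
\[
\int_\R\epsilon_a(T,y)\frac{dy}{1+y^2}\le\epsilon(T).
\]
If $r=1$, a single function $\epsilon$ serves for all $a\in C^1$.
\end{lemma}

\begin{proof}
Part (a) follows from (\ref{osel}) by bounded convergence.

For (b), suppose that $y$ is not an atom of $\nu_a$. Then for almost every $\rho$
we have $\eta=\min_k|y-\gamma_k(\rho)|>0$, and by (\ref{osel})
\begin{equation}\label{regular}
e^{-o(T)}e^{-2t\Gamma}\le G_t^*G_t\le e^{o(T)}e^{-2t\Gamma}
\qquad\text{uniformly on }[0,T].
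\end{equation}
Translating the interval by $\pm T/4$ shows that
$\int_{T/4}^{3T/4}e^{2st}dt\le e^{-|s|T/2}\int_0^Te^{2st}dt$ for real $s$. Hence
$z'\le e^{o(T)-\eta T/2}z$. By bounded convergence $\epsilon_a(T,y)\to0$, and
then the integral in (b) tends to $0$.

Let $r=1$, and suppose that $a_m\to a$ uniformly and $T_m\to\infty$. Since
$G_t=\exp(-\int_0^ta\circ\varphi_s\,ds)$, the estimate (\ref{regular}) holds on
$[0,T_m]$ for the cocycle of $a_m$, with the $\Gamma$ of $a$. So the integral in
(b) tends to $0$ uniformly on compact subsets of $C^0$, and in particular on each
ball of $C^1$. A diagonal choice gives one majorant for all these balls.
\end{proof}

We now fix the parameters:
\begin{equation}\label{param}
\epsilon_\lambda=\epsilon\big(\sqrt{\log\lambda}\big),\qquad
T_\lambda=\epsilon_\lambda^{1/3}\log\lambda,\qquad
\alpha=e^{-8KT_\lambda}.
\end{equation}
Then $\sqrt{\log\lambda}\le T_\lambda=o(\log\lambda)$. Thus
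$\alpha=\lambda^{-o(1)}$ and $\alpha\log\lambda\to0$. For $L=L_y$ and this
$\alpha$, we write $\psi(\tau)$ for $\psi_\alpha(\mu)$ and $\Psi(y)$ for
$\Psi_\alpha$. Let $k(\tau)$ be the number of singular values of $B-\tau$ which
are at most $\sqrt\alpha$.

\begin{prop}\label{P4}
For $|y|\le K_0+1$, the ratio $\Psi(y)/d$ is uniformly bounded and tends to
$\Phi(y)$. Moreover
\begin{equation}\label{few}
\iint_{|y|\le K_0+1}k(\tau)\,d\mu\,dy\le
\frac{C\,\epsilon_\lambda^{2/3}\,d}{\log\lambda}.
\end{equation}
\end{prop}

\begin{proof}
We combine (\ref{twosided}), (\ref{q1}) and Lemma \ref{class}(a). In the upper
bound of (\ref{twosided}) we take $T=T_\lambda$, so that $\alpha e^{2KT}\le1$. In
the lower bound we take $T=c_0\log\lambda$, so that $\log(3K/\alpha)=o(T)$. This
proves the first statement. For (\ref{few}), use Proposition \ref{P2},
(\ref{q2}) and Lemma \ref{class}(b), all with $T=T_\lambda$.
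\end{proof}

\section{The Grushin problem}\label{s5}
Let $I'=[\lambda+\sqrt w,\lambda+w-\sqrt w]$ and $\Pi'=1-\Pi$. Suppose that
$\mathrm{dist}(\tau,I')\le10K$. On $\mathrm{Ran}\,\Pi'$ the inverse of
$\Delta-\tau^2$ is $\cO(\lambda^{-1}w^{-1/2})$, whereas
$2i\tau a+V=\cO(\lambda)$. So for large $\lambda$ the compression
$\Pi'P(\tau)\Pi'$ is invertible. The Grushin problem
\[
\begin{pmatrix}P(\tau)&\Pi\\ \Pi&0\end{pmatrix}:\
H^2\times\mathrm{Ran}\,\Pi\to L^2\times\mathrm{Ran}\,\Pi
\]
is then well posed, and the entries of its inverse are
\begin{gather*}
E=(\Pi'P\Pi')^{-1}\Pi'=\cO(\lambda^{-1}w^{-1/2}),\qquad
E_{-+}=-\Pi P\Pi+\Pi PEP\Pi,\\
E_+=(1-EP)\Pi=\cO(1),\qquad E_-=\Pi(1-PE)=\cO(1).
\end{gather*}
They are holomorphic in $\tau$, $a$ and $V$. The eigenfrequencies in this region
are the zeros of $\det E_{-+}$, with the same multiplicities \cite{SjZw}, and
\begin{equation}\label{res}
P^{-1}=E-E_+E_{-+}^{-1}E_-,\qquad E_{-+}^{-1}=-\Pi P^{-1}\Pi .
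\end{equation}
Put $F(\tau)=-E_{-+}(\tau)/(2\lambda)$. On $\mathrm{Ran}\,\Pi$ we have
$(\Delta-\tau^2)/(2\lambda)=H-\tau+\cO(w^2/\lambda)$. Since $\theta\le1/3$, it
follows that
\begin{equation}\label{F}
F(\tau)=B-\tau+\cO(w^{-1/2}).
\end{equation}
In particular $\|F(\tau)^{-1}\|\le1$ if $|y|\ge K_0$.

Let $h_j$ be the eigenvalues of $\re B$. They lie within distance $K$ of $I$, and
each unit interval contains $\cO(N)$ of them. By Weyl's perturbation inequality,
the singular values of $B-\tau$ and of $F(\tau)$ differ by $\cO(1)$ from the
numbers $|h_j-\mu|$, when all are put in increasing order. We shall use this
together with
\begin{equation}\label{sums}
\sum_j\langle h_j-\mu\rangle^{-1}\le CN\log\lambda,\qquad
\sum_j\langle h_j-\mu\rangle^{-2}\le CN .
\end{equation}
Let $Q_\mu=[\mu,\mu+1]+i[-K_0-1,K_0+1]$.

\begin{lemma}\label{rough}
For $\mu\in I'$, the box $Q_\mu$ contains $\cO(N\log\lambda)$ eigenfrequencies,
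and
\begin{equation}\label{L2}
\big\|\log|\det F|-\psi^0\big\|_{L^2(Q_\mu)}\le CN\log\lambda .
\end{equation}
These estimates and (\ref{F}) are uniform for $a$ and $V$ in bounded subsets of
$L^\infty$. Moreover, for $|y|\le K_0+1$, the function
$\psi(\cdot+iy)-\psi^0$ is $\cO(N\log\lambda)$ in $L^2$ of every unit interval
of $\R$.
\end{lemma}

\begin{proof}
Let $\psi^1(\mu)=\sum_j\log\langle h_j-\mu\rangle$. By (\ref{sums}) and
Minkowski's inequality, $\psi^0-\psi^1$ is $\cO(N)$ in $L^2$ of each unit
interval. Comparing singular values, and using $\alpha\ge1/\lambda$, we find
\[
|\psi-\psi^1|\le CN\log\lambda,\qquad\log|\det F|-\psi^1\le CN\log\lambda .
\]
The first inequality proves the last assertion. When $y=K_0$ the second one holds
in absolute value, because $\|F^{-1}\|\le1$ there.

For $|y|\le9K$, the function $\sum_j\log|h_j-\tau+10iK|$ is harmonic and differs
from $\psi^1$ by $\cO(N)$. Subtract it from $\log|\det F|$. The result is
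subharmonic in the disc $D(\mu+iK_0,8K)$, is at most $CN\log\lambda$ there, and
is at least $-CN\log\lambda$ at the centre. By the Poisson--Jensen formula and
Harnack's inequality, its Riesz mass and its $L^2$ norm in $D(\mu+iK_0,2K)$ are
$\cO(N\log\lambda)$. This disc contains $Q_\mu$.
\end{proof}

\begin{lemma}\label{compare}
Uniformly for $\mu\in I'$ and $|y|\le K_0+1$,
\[
-k(\tau)\log_+\|F(\tau)^{-1}\|-o(N)\ \le\ \log|\det F(\tau)|-\psi(\tau)\ \le\ o(N).
\]
\end{lemma}

\begin{proof}
Let $s_j=s_j(B-\tau)$. By (\ref{F}), $|s_j(F)-s_j|\le Cw^{-1/2}$, and
$w^{-1/2}=o(\alpha)$. Hence
\[
\log|\det F|-\psi\le\sum_j\frac{Cw^{-1/2}}{(s_j^2+\alpha^2)^{1/2}}
\le Cw^{-1/2}N(\alpha^{-1}+\log\lambda)=o(N).
\]
For the lower bound, consider the differences
$\log s_j(F)-\frac12\log(s_j^2+\alpha^2)$. Those with $s_j>\sqrt\alpha$ are
$\cO(\alpha/s_j)$, so their sum is $\cO(N(\sqrt\alpha+\alpha\log\lambda))=o(N)$.
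Each of the other $k(\tau)$ is at least $-\log_+\|F^{-1}\|$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s6}
Let $\chi\in C_0^\infty(I')$ equal $1$ on
$[\lambda+2\sqrt w,\lambda+w-2\sqrt w]$. At each end, let it be a fixed monotone
step dilated by $\sqrt w$. Let $f\in C_0^\infty((-K_0-1,K_0+1))$.

Each unit interval near $\lambda$ lies in the set $I'$ of some window. By Lemma
\ref{rough} and (\ref{strip}), only $\cO(\sqrt wN\log\lambda)=o(d)$
eigenfrequencies therefore have $\re\tau\in I$ and $\chi(\re\tau)\ne1$. Since the
Laplacian of $\frac1{2\pi}\log|\det F|$ is the counting measure of the zeros,
\[
\sum_{\re\tau\in I}f(\im\tau)
=\frac1{2\pi}\iint\big(\chi(\mu)f''(y)+\chi''(\mu)f(y)\big)\log|\det F|\,d\mu\,dy+o(d).
\]

The term containing $\chi''$ is $o(d)$. Indeed, (\ref{L2}) allows us to replace
$\log|\det F|$ by $\psi^0$ in it, and for each $j$
\[
\int\chi''(\mu)\log|\mu-h_j|\,d\mu
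=-\mathrm{p.v.}\!\int\frac{\chi'(\mu)}{\mu-h_j}\,d\mu=\cO(w^{-1/2}).
\]

In the term containing $f''$ we may subtract $\psi^0(\mu)$, because
$\int f''\,dy=0$. Next, uniformly in $y$,
\[
\int\chi\,(\psi-\psi^0)\,d\mu=\pi\Psi(y)+o(d).
\]
To see this, use Lemma \ref{rough} within distance $2\sqrt w$ of $\partial I$,
which gives a contribution $\cO(\sqrt wN\log\lambda)$. On the rest of the support
of $1-\chi$ use Proposition \ref{P1}(a), which gives $\cO(d/\sqrt w)$. By
Proposition \ref{P4} and the identity $\Phi''=2\nu_a$, we arrive at
\begin{equation}\label{key}
\sum_{\re\tau\in I}f(\im\tau)=d\int f\,d\nu_a
+\frac1{2\pi}\iint\chi f''\big(\log|\det F|-\psi\big)\,d\mu\,dy+o(d).
\end{equation}

To prove (a), we may take $f$ as above and convex on $[-K_0,K_0]$. This interval
contains the decay rates in question and the support of $\nu_a$. For
$|y|\le K_0$ we use $f''\ge0$ and the upper bound of Lemma \ref{compare}. For
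$|y|\ge K_0$ we have $\|F^{-1}\|\le1$, so the same lemma gives
$\log|\det F|-\psi=o(N)$. The double integral in (\ref{key}) is therefore at most
$o(Nw)=o(d)$, and (a) follows.

We prove (b) in a slightly stronger form, which is needed for Theorem \ref{T3}.

\begin{prop}\label{P5}
There is a non-decreasing function $\kappa(\mu)\to\infty$, depending only on the
metric and on $a$, with the following property. If
$\|P(\tau)^{-1}\|\le\mu^{\kappa(\mu)}$ for large $\mu=\re\tau$, outside a set of
finite area, then $(a,V)$ obeys the Weyl law. If $r=1$, a single function
$\kappa$ serves for all $a\in C^1$.
\end{prop}

\begin{proof}
Define $\kappa$ by $\kappa(2\lambda)=\epsilon_\lambda^{-1/3}$. It depends only on
the function $\epsilon$ of Lemma \ref{class}. Let
$\Omega=I'+i[-K_0-1,K_0+1]$, and let $\Omega_0\subset\Omega$ be the part where the
resolvent bound fails.

On $\Omega\setminus\Omega_0$, (\ref{res}) gives
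$\log_+\|F^{-1}\|\le C\epsilon_\lambda^{-1/3}\log\lambda$. By Lemma \ref{compare}
and (\ref{few}),
\[
\iint_{\Omega\setminus\Omega_0}\big|\log|\det F|-\psi\big|\,d\mu\,dy
\le C\epsilon_\lambda^{1/3}d+o(d)=o(d).
\]
The area of $\Omega_0$ is $\cO(1)$. By Lemma \ref{rough} and the Cauchy--Schwarz
inequality, the same integral over $\Omega_0$ is $\cO(\sqrt wN\log\lambda)=o(d)$.
So the double integral in (\ref{key}) is $o(d)$. This proves the law for smooth
$f$, and the case of continuous $f$ follows by uniform approximation.
\end{proof}

\section{Estimate of the probability that $E_{-+}^{-1}$ is large}\label{s7}
In this section $a_0$ and $V_0$ are bounded and symmetric, and $(a,V)$ is either
$(a_0+q,V_0)$ or $(a_0,V_0+q)$. Thus $q$ enters $P(\tau)$ through a term
$\varsigma q$, where $\varsigma=2i\tau$ or $\varsigma=1$. Put
$\sigma(\Lambda)=\min\{\sigma_j:\mu_j\le\Lambda\}$.

\begin{prop}\label{P6}
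There is a constant $C_0$, depending only on $n$, such that under Hypothesis
\ref{H} the following holds almost surely. For large $\mu=\re\tau$, and outside a
set of finite area,
\begin{equation}\label{tempered}
\|P(\tau)^{-1}\|\le\mu^{C_0}\,\sigma(\mu^{C_0})^{-2}.
\end{equation}
\end{prop}

Fix $R\ge1$. We use Section \ref{s5} with $\theta=1/3$, uniformly for complex
symmetric $q$ with $\|q\|_\infty\le9R$, and we choose $K_0$ accordingly. Below,
the exponents of $\lambda$ depend only on $n$, while $\lambda$ is large in terms
of all the data. Put
\[
D(\tau,q)=\det F(\tau).
\]
This function is holomorphic in both variables, and
$\log|D|\le Cd\log\lambda\le\lambda^n$.

Let $\pi_k$ be the projection on the $k$-th coordinate axis of $\C^r$, and
\[
\mathcal V_\Lambda=\{e_j\pi_k:\ \mu_j\le\Lambda,\ 1\le k\le r\}.
\]
This set has $\cO(\Lambda^n)$ elements, each of sup norm $\cO(\Lambda^n)$. We
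write $\partial_v$ for the derivative in $q$ in the direction $v$. The next lemma
is the only place where symmetry is used.

\begin{lemma}\label{hess}
There are $C_1,C_2$, depending only on $n$, such that with $\Lambda=\lambda^{C_1}$
we have, whenever $D(\tau,q)\ne0$,
\[
\|P(\tau)^{-1}\|^2\le\lambda^{C_2}\Big(1+\max_{v,v'\in\mathcal V_\Lambda}
|\partial_v\partial_{v'}\log D(\tau,q)|\Big).
\]
\end{lemma}

\begin{proof}
Let $m=\|E_{-+}^{-1}\|$ and $\mathcal K=E_+E_{-+}^{-1}E_-$. Differentiating the
inverse of the Grushin problem gives
\[
\partial_vE_{-+}=-\varsigma E_-vE_+,\qquad
\partial_v\partial_{v'}E_{-+}=\varsigma^2E_-(vEv'+v'Ev)E_+ .
\]
Therefore
\begin{equation}\label{second}
\partial_v\partial_{v'}\log D=-\varsigma^2\,\tr(v\mathcal Kv'\mathcal K)
+\cO\big(\lambda^{n+2}\|v\|_\infty\|v'\|_\infty\,m\big).
\end{equation}

Both $P(\tau)$ and $\Pi$ are symmetric for the bilinear form $\int u\cdot u'\,dx$.
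Hence $E_-$ is the transpose of $E_+$, and the kernel of $\mathcal K$ satisfies
$\mathcal K_{lk}(x',x)=\mathcal K_{kl}(x,x')$. For $v=e_i\pi_k$ and $v'=e_j\pi_l$
this gives
\begin{equation}\label{square}
\tr(v\mathcal Kv'\mathcal K)=\iint\mathcal K_{kl}(x,x')^2\,e_i(x)e_j(x')\,dx\,dx' .
\end{equation}

We show that one of these Fourier coefficients is large. Let
$u_0\in\mathrm{Ran}\,\Pi$ be a unit vector and $u=E_+u_0$. Then $\|u\|=\cO(1)$
and
\[
\Delta u=(\tau^2-2i\tau a-V)u-E_{-+}u_0 .
\]
The coefficient of $u$ is $\cO(\lambda^2)$ in $L^\infty$. The last term lies in
$\mathrm{Ran}\,\Pi$, so it is polynomially bounded in $L^\infty$. Finitely many
applications of $L^p$ elliptic regularity give $\|u\|_{C^1}\le\lambda^C$.
Consequently $\|\mathcal K\|_{C^1(M\times M)}\le\lambda^{C_3}m$, with
$C_3=C_3(n)$.

Since $\Pi\mathcal K\Pi=E_{-+}^{-1}$, some entry $\mathcal K_{kl}$ has $L^2$ norm
at least $m/r$. For this entry,
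\[
\|\mathcal K_{kl}^2\|_{L^2}\ge c\,\|\mathcal K_{kl}^2\|_{L^1}\ge c'm^2,\qquad
\|\mathcal K_{kl}^2\|_{H^1}\le C\lambda^{2C_3}m^2 .
\]
Take $C_1=2C_3+1$. The part of the Fourier series of $\mathcal K_{kl}^2$ with
$\max(\mu_i,\mu_j)>\Lambda$ then has $L^2$ norm $\cO(m^2/\lambda)$. So some
coefficient (\ref{square}) with $\mu_i,\mu_j\le\Lambda$ has modulus at least
$c''\Lambda^{-n}m^2$.

By (\ref{second}) and $|\varsigma|\ge1$, we obtain
$m^2\le\lambda^C(m+\max|\partial_v\partial_{v'}\log D|)$. Since
$\|P^{-1}\|\le1+Cm$ by (\ref{res}), the lemma follows.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{P6}.}
Let $p$ be a large integer, and choose $\lambda$ so that $p=\lambda+w/2$. Then
$Q_p$ lies in the region of Section \ref{s5}. Call $(\tau,q)$ \emph{admissible} if
\[
\tau\in Q_p,\qquad\|q\|_\infty\le R,\qquad\log|D(\tau,q)|\ge-\lambda^{n+2}.
\]
By (\ref{L2}), $\log|D|$ is $\cO(\lambda^n)$ in $L^1(Q_p)$. So for each $q$ with
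$\|q\|_\infty\le R$, the non-admissible $\tau\in Q_p$ form a set of area
$\cO(\lambda^{-2})$.

Fix $\tau\in Q_p$ and put
\[
\eta=\sigma(\Lambda)^2\Lambda^{-2n}\lambda^{-n-4}.
\]
Let $v$ be an element of $\mathcal V_\Lambda$, or a sum of two distinct elements.
Let $\mathcal B_v$ be the set of $q$ for which $(\tau,q)$ is admissible and
$|\partial_v^2\log D|>\lambda^{n+3}\eta^{-2}$. We claim that, on every real line
$t\mapsto q_0+tv$, the set $\mathcal B_v$ has measure $\cO(\lambda^{n+2}\eta)$ in
$t$.

We may assume that $(\tau,q_0)$ is admissible. Then all admissible points of the
line satisfy $|t|\le t_*:=2R/\|v\|_\infty$, and $t_*\ge\eta$. The function
$g(t)=D(\tau,q_0+tv)$ is holomorphic for complex $|t|\le4t_*$, and
$\log|g(t)/g(0)|\le2\lambda^{n+2}$ there. By Jensen's formula it has
$\cO(\lambda^{n+2})$ zeros $t_i$ with $|t_i|\le2t_*$. By the
Borel--Carath\'eodory and Cauchy inequalities,
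\[
|(\log g)''(t)|\le\sum_i|t-t_i|^{-2}+C\lambda^{n+2}t_*^{-2},\qquad|t|\le t_* .
\]
The right side is $\cO(\lambda^{n+2}\eta^{-2})$ unless $t$ is within distance
$\eta$ of some $t_i$. This proves the claim.

Condition on all the random coefficients except the one or two which occur in $v$.
The remaining coefficients $\sigma_j\xi_j^{kk}$ have a joint density
$\cO(\sigma(\Lambda)^{-2})$, and they lie in a fixed bounded set when
$\|q_\omega\|_\infty\le R$. By the claim and Fubini's theorem,
\[
\mathbb P(q_\omega\in\mathcal B_v)\le C\sigma(\Lambda)^{-2}\lambda^{n+2}\eta
=C\Lambda^{-2n}\lambda^{-2}.
\]
There are $\cO(\Lambda^{2n})$ directions $v$, so the union of these events has
probability $\cO(\lambda^{-2})$.

Suppose that $(\tau,q)$ is admissible and that $q$ lies in no $\mathcal B_v$. By
polarization, all the second derivatives in Lemma \ref{hess} are
$\cO(\lambda^{n+3}\eta^{-2})$. So (\ref{tempered}) holds at $\tau$, with a
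suitable $C_0(n)$.

We now integrate over $\tau\in Q_p$ and obtain
\[
\mathbb E\Big[1_{\|q_\omega\|_\infty\le R}\
\mathrm{area}\{\tau\in Q_p:\ (\ref{tempered})\text{ fails}\}\Big]\le Cp^{-2}.
\]
This is summable in $p$, and (\ref{strip}) covers the region $|y|\ge K_0$. Hence
the conclusion holds almost surely on the event $\|q_\omega\|_\infty\le R$.
Letting $R\to\infty$ through the integers completes the proof.
\hfill$\square$

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{s8}
In Theorem \ref{T2} we have $\sigma(\Lambda)\ge c\langle\Lambda\rangle^{-s}$, so
the right side of (\ref{tempered}) is bounded by a power of $\mu$. The damping is
almost surely H\"older continuous. Theorem \ref{T1}(b) therefore applies to
almost every realization, which proves Theorem \ref{T2}.

For Theorem \ref{T3}, let $\kappa$ be given by Proposition \ref{P5}. In case (a)
we take the function which serves for all scalar $C^1$ dampings. In case (b) we
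take the one attached to $a_0$. Choose a non-decreasing function $\kappa_1\ge0$
which tends to infinity so slowly that $\kappa_1(\mu^{C_0})=o(\kappa(\mu))$. Put
\[
\sigma_j=\langle\mu_j\rangle^{-\kappa_1(\mu_j)},
\]
and let the $\xi_j$ be diagonal, with independent entries uniform on $[-1,1]$.

The $\sigma_j$ decrease faster than any power of $\mu_j$. So (\ref{series})
converges in $C^\infty$ uniformly in $\omega$, Hypothesis \ref{H} holds, and the
law of $q_\omega$ has compact support in $C^\infty$. The right side of
(\ref{tempered}) is at most $\mu^{\kappa(\mu)}$ for large $\mu$. Propositions
\ref{P6} and \ref{P5} now give Theorem \ref{T3}.
\hfill$\square$

\section{Proof of Theorem \ref{T4}}\label{s9}
The Weyl law tells us how fast the evolution contracts volume in $\mathcal S$. We
show that only the Oseledets subspace is contracted that fast.

The variables $u_\pm=(\langle H\rangle u\mp i\dot u)/\sqrt2$ identify the energy
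space unitarily with $L^2\times L^2$. In these variables
\[
\mathcal A=H_0+i\begin{pmatrix}a&-a\\-a&a\end{pmatrix}+\cO(1)\langle H\rangle^{-1},
\qquad H_0=\begin{pmatrix}H&0\\0&-H\end{pmatrix}.
\]
We write $\Pi$ for $\Pi\oplus0$. Then $\Pi\mathcal A\Pi=B+\cO(1/\lambda)$ and
$\Pi\mathcal A(1-\Pi)=\cO(1)$. Let $\iota$ be the inclusion of $\mathcal S$ in
the energy space, and $\mathcal C=\mathcal A|_{\mathcal S}$. We have
$\dim\mathcal S=\cO(d)$.

\medskip\noindent\textit{Localization in frequency.}
Choose an orthonormal basis $(f_j)$ of $\mathcal S$ in which $\mathcal C$ is
triangular, with diagonal entries $\tau_j$. Since $\mathcal C-\mathcal C^*$ is
$\cO(1)$, the strictly triangular part is $\cO(\sqrt d)$ in Hilbert--Schmidt
norm. Hence
\[
\sum_j\|(H_0-\re\tau_j)f_j\|^2=\cO(d).
\]
All but $o(d)$ of the $\re\tau_j$ lie in $I'$, so
\begin{equation}\label{loc}
\|(1-\Pi)\iota\|_\HS^2\le\cO(d/w)+o(d)=o(d).
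\end{equation}

Let $Y=\Pi\iota\iota^*\Pi$, so that $0\le Y\le1$. By Lemma \ref{calc}, every
sequence $\lambda\to\infty$ has a subsequence along which
\begin{equation}\label{weak}
\frac1d\tr(\cT_bY)\longrightarrow\frac1r\int_{SM}\tr(b\,\varpi)\,d\rho
\qquad\text{for all continuous }b,
\end{equation}
where $\varpi$ is a measurable matrix function with $0\le\varpi\le1$. Indeed, the
functionals on the left are uniformly bounded on $C^0$, and at $b=g^*g$ any limit
lies between $0$ and $r^{-1}\int\tr b\,d\rho$. We have
$\dot u=i(u_+-u_-)/\sqrt2$, and $\|\cT_b-\Pi\Op(b)\Pi\|\to0$ for smooth $b$. In
view of (\ref{loc}), it is enough to show that $\varpi=1_{(y,\infty)}(\Gamma)$.

\medskip\noindent\textit{Contraction of volume.}
Fix $T\ge1$, and extend $U=e^{iTB}$ by the identity on $\mathrm{Ran}(1-\Pi)$. By
(\ref{loc}), $\|\Pi\iota\,\mathcal C-B\Pi\iota\|_\HS=o(\sqrt d)$. Duhamel's formula
and (\ref{loc}) then give
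\[
\|\iota e^{iT\mathcal C}-U\iota\|_\HS=o(\sqrt d).
\]
The matrices $(e^{iT\mathcal C})^*e^{iT\mathcal C}$ and $\iota^*U^*U\iota$ thus
differ by $o(d)$ in trace norm. Both are bounded above and below by positive
constants. Therefore
\[
-2T\sum_j\im\tau_j=\log\det(\iota^*U^*U\iota)+o(d)
\ge\tr\big(\log(U^*U)\,Y\big)+o(d),
\]
by Jensen's inequality in an eigenbasis of $\iota^*U^*U\iota$.

Put $\Gamma_T=-\frac1{2T}\log(G_T^*G_T)$. By (\ref{egorov}) and polynomial
approximation of the logarithm,
$\|\log(U^*U)+2T\,\cT_{\Gamma_T}\|_2\to0$. Also $\dim\mathcal S=\tr Y+o(d)$. So
\[
\frac1d\sum_j(\im\tau_j-y)\le\frac1d\tr(\cT_{\Gamma_T-y}\,Y)+o(1).
\]
We let $\lambda\to\infty$, using the Weyl law on the left and (\ref{weak}) on the
right, and then let $T\to\infty$. This gives
\[
\int_{SM}\tr(\Gamma-y)_+\,d\rho\le\int_{SM}\tr\big((\Gamma-y)\,\varpi\big)\,d\rho .
\]
Since $0\le\varpi\le1$, the opposite inequality holds pointwise. So the two
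integrands agree almost everywhere. As $\Gamma-y$ is invertible almost
everywhere, this forces $\varpi=1_{(y,\infty)}(\Gamma)$.
\hfill$\square$

\end{document}
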